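\documentclass[10pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{parn}{}[subsection]
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_{a}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{Proper twin-triangular $\mathbb{G}_{a}$-actions in arbitrary dimension}
\author{Claude}
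\date{Autonomous unpublished manuscript}
\keywords{Additive group; twin-triangular derivation; proper action; cancellation problem}
\subjclass[2020]{14R20, 14R10, 14L30}

\begin{abstract}
We consider the additive group actions generated by the derivations $r\partial_{y}+p_{1}(y)\partial_{z_{1}}+\cdots+p_{m}(y)\partial_{z_{m}}$ of a polynomial ring over a Dedekind $\Q$-algebra. For $m=2$, Dubouloz and Finston proved over $\C$ that the proper ones are translations. We extend this to all $m\geq4$ when $r$ is squarefree, and more generally when certain curves attached to the action are at worst nodal. For $m=3$ the same hypothesis gives a slice. Some hypothesis is necessary: for every $m\geq3$ we construct proper actions of this form which are not locally trivial. We also construct one on $\A^{5}_{\C}$ which has a slice but whose quotient is not isomorphic to $\A^{4}_{\C}$.
\end{abstract}

\maketitle

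\section*{Introduction}

A fixed point free action of the additive group $\Ga$ on the complex affine space $\A^{n}$ is a translation if $n\leq3$, by theorems of Rentschler \cite{Ren} and Kaliman \cite{Kal04}. This fails for $n=4$, and from dimension $5$ on it fails even for proper actions \cite{Win,DF95}. The positive results on proper actions in dimension $4$ began with the \emph{twin-triangular} ones, generated by the derivations $r\partial_{y}+p_{1}(y)\partial_{z_{1}}+p_{2}(y)\partial_{z_{2}}$ of $A[y,z_{1},z_{2}]$. Deveney and Finston \cite{DFtwin} showed that a proper action of this kind is a translation when $A=\C[x]$ and $r$ has simple roots, and Dubouloz and Finston \cite{DuF} did so for every $r$ in every complex Dedekind domain $A$. The shape of the derivation was then relaxed, first to triangular actions by Dubouloz, Finston and Jaradat \cite{DFJ} and then to all actions on $\A^{4}$ preserving a coordinate by Kaliman \cite{Kal18}.

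All these results concern affine $3$-space over a base. Here we keep the shape of the derivation and let the dimension grow. So let $A$ be a Dedekind domain containing $\Q$ and let
\[
\partial=r\partial_{y}+P_{1}'(y)\partial_{z_{1}}+\cdots+P_{m}'(y)\partial_{z_{m}},\qquad r\in A\setminus\{0\},\quad P=(P_{1},\ldots,P_{m})\in A[y]^{m}.
\]
At each prime $\p$ containing $r$, the vector $P$ reduces to a polynomial curve $P_{\p}$ in $\A^{m}$. We prove in Theorem \ref{thm:main} that \emph{if the action is proper and $P_{\p}$ is at worst nodal whenever $r\in\p^{2}$, then $\partial$ has a slice, and the action is a translation provided that $m\neq3$.} The condition on the curves is empty if $r$ is squarefree. It follows from properness if $m=2$, so that the theorem of \cite{DuF} is a special case.

We then show in Theorem \ref{thm:sharp} that the condition cannot be dropped. For $A=\C[x]$, every $m\geq3$ and every $r=x^{N}$ with $N\geq2$, \emph{there is a proper twin-triangular action which is not Zariski locally trivial}. If $N\geq4$, one ordinary triple point suffices for this. Moreover, even a slice does not make the action a translation: \emph{there is a twin-triangular derivation of $\C[x,y,z_{1},z_{2},z_{3}]$ which has a slice and whose kernel is not a polynomial ring.}

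The closest earlier work in higher dimension is that of van den Essen and van Rossum \cite{vdEvR}, which builds on a construction of Asanuma \cite{Asa}. It treats the case $A=\C[x]$, $r=x$, $P\in\C[y]^{m}$: there is a slice exactly when $P$ is a closed embedding, and the kernel is a polynomial ring when this embedding is rectifiable. Knotted lines in $\A^{3}$ were proposed there as a source of counterexamples to the Cancellation Problem. The first counterexample in characteristic zero, of a different kind, was found in 2026 by OpenAI \cite{OAI}, and it was generalized by Asok, Dubouloz, Wendt and Wittich \cite{ADWW}. These examples come from embeddings of a plane in the cylinder over a Danielewski surface. Ours is independent of them. It shows that cancellation already fails for twin-triangular actions, once the curve is allowed a singular reduction.

Our results do not decide whether the actions of Theorem \ref{thm:main} are always translations when $m=3$. That case includes Asanuma's varieties attached to knotted lines, which are flexible \cite{ADWW} and so escape our method. Nor do they decide whether every proper action on $\A^{4}$ is a translation.

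To explain the idea, take $A=\C[[x]]$. The invariants $t=P(y)-rz$ map $\A^{m+1}_{A}$ to the $x$-adic tube of radius $|r|$ around the curve $P$, and properness says that this tube does not run into itself. A slice exists when $y$ can be approximated on the tube by a polynomial in $t$. Near a node, a linear function tells the two branches apart and the approximation is possible. For the counterexamples we let many branches pass close to one point, where under magnification they look like $n$ general lines of $\A^{3}$. These can be told apart by polynomials of degree about $\sqrt{6n}$, which gives a slice as soon as $N$ exceeds that degree. On the other hand, the leading form of an invariant must have high multiplicity at the $n$ points at infinity of the lines. If $N$ is small compared to $n$, such a form has an irrational component, and this prevents the invariant from being a coordinate. The two requirements on $N$ are compatible for large $n$.

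The first section contains the criteria for properness and for the existence of a slice. They are applied in the second section to obtain the positive results and in the third to construct the examples.

\section{Preliminaries on twin-triangular $\Ga$-actions over a Dedekind domain}

\subsection{The curves attached to an action}

\begin{parn}
Let $A$ be a Dedekind domain containing $\Q$, let $X=\Spec(A)$, $m\geq2$ and $B=A[y,z_{1},\ldots,z_{m}]$, and let $r\neq0$, $P$ and $\partial$ be as in the introduction. The kernel $R$ of $\partial$ contains the components $t_{i}=P_{i}(y)-rz_{i}$ of $t$. The action on $\A^{m+1}_{X}=\Spec(B)$ is
\[
T\cdot(y,z)=(y+rT,\;z+T\Delta(y,y+rT)),\qquad\text{where }\Delta(y,y')=\frac{P(y')-P(y)}{y'-y}\in A[y,y']^{m}.
\]
A \emph{slice} is an element $s\in B$ with $\partial s=1$. It gives $B=R[s]$, so that the action is equivariantly trivial, and in particular proper. The action is a \emph{translation} if in addition $R$ is a polynomial ring over $A$.

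For a prime $\p$ containing $r$, we write $P_{\p}:\A^{1}\to\A^{m}$ for the reduction of $P$ over an algebraic closure of $A/\p$. We call it \emph{unramified} if its derivative vanishes nowhere. We call it \emph{nodal} if it is unramified, no point has more than two preimages, and the derivatives at two distinct points with the same image are linearly independent. Closed embeddings are nodal.
\end{parn}

\subsection{Criteria for properness and for the existence of a slice}

\begin{parn}
By a \emph{collision} we mean a valuation ring $V$ over $A$ in which $r$ is a nonzero non-unit, together with elements $y,y'\in V$ such that $y'-y$ is a unit and $P(y')\equiv P(y)$ modulo $r$.
\end{parn}

\begin{lem}\label{lem:proper}
The action is proper if and only if every $P_{\p}$ is unramified and there is no collision.
\end{lem}

\begin{proof}
By the valuative criterion, properness means that for every valuation ring $V$ over $A$, all $y,y'\in V$ and all $T\in\Frac(V)$,
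\begin{equation}\label{eq:val}
y'-y=rT\ \text{ and }\ T\Delta(y,y')\in V^{m}\quad\Longrightarrow\quad T\in V.
\end{equation}
A collision violates this with $T=(y'-y)/r$. A zero $a$ of $P_{\p}'$ in a field $\kappa$ violates it with $V=\kappa[[\epsilon]]$, $y=y'=a$ and $T=1/\epsilon$. Conversely, suppose that all $P_{\p}$ are unramified and that \eqref{eq:val} fails. Then neither $r$ nor any component of $\Delta(y,y')$ is a unit of $V$. Since $\Delta(y,y)=P'(y)$, the difference $y'-y$ must be a unit. So $r\neq0$ in $V$, and $P(y')-P(y)=rT\Delta(y,y')$ shows that we have a collision.
\end{proof}

\begin{lem}\label{lem:slice}
Suppose that for every prime $\p$ containing $r$, the curve $P_{\p}$ is unramified and
\begin{equation}\label{eq:approx}
x^{N-1}y\in A_{\p}[P]+x^{N}A_{\p}[y],
\end{equation}
where $x$ is a uniformizing parameter of $A_{\p}$ and $rA_{\p}=x^{N}A_{\p}$. Then $\partial$ has a slice $s$. Moreover $\hat{y}=y-rs$ is then invariant.
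\end{lem}

\begin{proof}
The ideal $A\cap\partial B$ contains $r$ and its formation commutes with localization, so we may assume that $A=A_{\p}$. Choose a polynomial $Q$ over $A$ with $Q(P)\equiv x^{N-1}y$ modulo $x^{N}$. Then $Q(t)/x^{N-1}$ belongs to $R$ and is congruent to $y$ modulo $x$. Choose $a_{i}\in A[y]$ with $\sum a_{i}P_{i}'\equiv1$ modulo $x$. If $h\in R$ is congruent to $y$ modulo $x^{l}$, where $1\leq l<N$, then by Taylor's formula
\[
h+\sum_{i}a_{i}(h)\bigl(t_{i}-P_{i}(h)\bigr)\equiv h+\sum_{i}a_{i}(h)P_{i}'(h)(y-h)\equiv y\pmod{x^{l+1}}.
\]
By induction some $\hat{y}\in R$ is congruent to $y$ modulo $r$, and $(y-\hat{y})/r$ is a slice. The last assertion follows from $\partial y=r$.
\end{proof}

\section{Twin-triangular $\Ga$-actions with nodal curves}

\subsection{Proper actions with nodal curves are translations}

\begin{thm}\label{thm:main}
Let $\partial$ generate a proper twin-triangular action on $\A^{m+1}_{X}$. If $m\geq3$, assume that $P_{\p}$ is nodal for every prime $\p$ such that $r\in\p^{2}$. Then $\partial$ has a slice. If $m\neq3$, the action is a translation.
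\end{thm}

\begin{cor}
Let $n\geq4$ and let $r\in\C[x]$ be a nonzero polynomial with simple roots. A proper $\Ga$-action on $\A^{n}_{\C}$ generated by $r(x)\partial_{y}+\sum_{i=1}^{n-2}p_{i}(x,y)\partial_{z_{i}}$ is equivariantly trivial, and it is a translation if $n\neq5$.
\end{cor}

\begin{parn}
The proof has three steps. Proposition \ref{prop:emb} shows that under the hypotheses of the theorem all the curves $P_{\p}$ are nodal. Proposition \ref{prop:nodal} then provides a slice. Finally, Propositions \ref{prop:four} and \ref{prop:two} identify the quotient for $m\geq4$ and for $m=2$. Given $\p$, we let $x$ and $N$ be as in Lemma \ref{lem:slice} and we let $\kappa$ be an algebraic closure of $A/\p$. Cohen's structure theorem provides a faithfully flat extension $A_{\p}\to A'=\kappa[[x]]$.
\end{parn}

\begin{prop}\label{prop:emb}
Suppose that the action is proper and that $r\in\p$. If $r\notin\p^{2}$ or if $m=2$, then $P_{\p}$ is a closed embedding.
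\end{prop}

\begin{proof}
The morphism $P_{\p}$ is unramified and finite, so it is enough to check that it is injective. Suppose that $P_{\p}(a)=P_{\p}(a')$ with $a\neq a'$ in $\kappa$. If $N=1$, then $(A',a,a')$ is a collision, which is impossible.

Let $m=2$. The normalization of the image of $P_{\p}$ is an affine line, and an unramified self-map of $\A^{1}_{\kappa}$ has degree one. So $P_{\p}$ is birational onto its image, and $\Delta_{1},\Delta_{2}$ have only finitely many common zeros modulo $x$. The maximal ideal $\m=(x,y-a,y'-a')$ of $A'[y,y']$ has height $3$. It contains a minimal prime $\mathfrak{q}$ of $(\Delta_{1},\Delta_{2})$, which has height at most $2$ and therefore does not contain $x$. A valuation ring of the fraction field of $A'[y,y']_{\m}/\mathfrak{q}$ dominating this local ring is then a collision.
\end{proof}

\begin{prop}\label{prop:nodal}
If the action is proper and all the curves $P_{\p}$ are nodal, then $\partial$ has a slice.
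\end{prop}

\begin{proof}
By Lemma \ref{lem:slice} and faithful flatness, it is enough to show for each $\p$ that $x^{N-1}$ annihilates the cokernel of the finite homomorphism
\[
A'[t_{1},\ldots,t_{m}]\longrightarrow(A'/x^{N})[y],\qquad t_{i}\mapsto P_{i}(y).
\]
We check this over the completed local ring $\mathcal{O}$ of the source at a closed point $o$ of $\A^{m}_{\kappa}$. The target becomes the product of the rings $(A'/x^{N})[[y-a]]$, $a\in P_{\p}^{-1}(o)$. Each of them is a quotient $\mathcal{O}/I_{a}$, because $P_{\p}$ is unramified. So the cokernel is zero unless $o$ has two preimages $a,a'$, in which case it is isomorphic to $S=\mathcal{O}/(I_{a}+I_{a'})$. The two branches have distinct tangents, so $S/xS=\kappa$. Hence $S=A'/x^{e}$ for some $e\leq N$. If $e=N$, then lifting to $A'$ the images of $y$ under $\mathcal{O}/I_{a}\to S$ and $\mathcal{O}/I_{a'}\to S$ gives a collision. Thus $e\leq N-1$.
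\end{proof}

The next step uses general projection, in the same way as the rectification of lines in $\A^{m}$ for $m\geq4$ \cite{Jel,Kal91}.

\begin{prop}\label{prop:four}
If $m\geq4$, an action as in Proposition \ref{prop:nodal} is a translation.
\end{prop}

\begin{proof}
If $r$ is a unit, then $B=A[t][y/r]$ and there is nothing to prove. Otherwise $\Delta\neq0$, and we let $\Sigma\subset\PP^{m-1}_{X}$ be the closure of the image of the rational map $\A^{2}_{X}\dashrightarrow\PP^{m-1}_{X}$ defined by $\Delta$. Since $\Sigma$ is integral and dominates $X$, all its fibers have dimension at most $2<m-1$. Points with rational coordinates are dense in every fiber of $\PP^{m-1}_{X}$. So after a $\Q$-linear change of the $z_{i}$, we may assume that $[0:\cdots:0:1]$ lies in none of the finitely many fibers $\Sigma_{\p}$ with $r\in\p$.

Let $V$ be a valuation ring over $A$ in which $r$ is not a unit, and let $y,y'\in V$. If $\Delta(y,y')\neq0$, it defines a $V$-point of $\Sigma$, whose closed point differs from $[0:\cdots:0:1]$. In all cases we get an equality of ideals of $V$,
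\begin{equation}\label{eq:proj}
\bigl(\Delta_{1}(y,y'),\ldots,\Delta_{m-1}(y,y')\bigr)=\bigl(\Delta_{1}(y,y'),\ldots,\Delta_{m}(y,y')\bigr).
\end{equation}
By \eqref{eq:val}, the restriction of $\partial$ to $B^{\circ}=A[y,z_{1},\ldots,z_{m-1}]$ generates a proper action. Taking $V=\kappa$ in \eqref{eq:proj} shows that its curves identify the same pairs $a\neq a'$ as the $P_{\p}$. Taking $V=\kappa[[\epsilon]]$, $y=a+\alpha\epsilon$ and $y'=a'+\alpha'\epsilon$ with $(\alpha,\alpha')\in\kappa^{2}\setminus\{0\}$, we see that the derivatives at such a pair remain independent. So these curves are nodal.

By Proposition \ref{prop:nodal}, we have $B^{\circ}=R^{\circ}[s]$, where $R^{\circ}=R\cap B^{\circ}$ and $s$ is a slice. Then $\partial$ is surjective on $B^{\circ}$, so $z=z_{m}-b$ is invariant for some $b\in B^{\circ}$. Therefore $B=R^{\circ}[z,s]$ and $R=R^{\circ}[z]\simeq R^{\circ}[s]=B^{\circ}$ is a polynomial ring over $A$.
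\end{proof}

An automorphism of an affine space is called \emph{elementary} if it adds to one coordinate a polynomial in the others.

\begin{prop}\label{prop:two}
Suppose that for every $\p$ containing $r$, a product of elementary automorphisms over $A/\p$ carries $P_{\p}$ to $y\mapsto(y,0,\ldots,0)$. Then $\partial$ is conjugate to a partial derivative by a product of elementary $A$-automorphisms of $B$. The hypothesis holds for every proper action with $m=2$.
\end{prop}

\begin{proof}
Let $\varphi$ be a polynomial over $A$ in the $t_{i}$, $i\neq j$. Replacing $z_{j}$ by $z_{j}+(\varphi(P)-\varphi(P-rz))/r$ is an elementary change of coordinates which replaces $P_{j}$ by $P_{j}+\varphi(P)$. Adding polynomials in $y$ to the $z_{i}$ changes $P$ by arbitrary multiples of $r$.

By the Chinese remainder theorem we may thus assume that $P_{1}\equiv y$ modulo the radical of $rA$. Then $P_{1}$ generates $(A/r)[y]$. So we can arrange first that $P_{2}=y$, and then that $P_{i}=0$ for $i\neq2$. Now $\partial=r\partial_{y}+\partial_{z_{2}}$, and it remains to replace $y$ by $y-rz_{2}$.

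If the action is proper and $m=2$, then $P_{\p}$ is a closed embedding by Proposition \ref{prop:emb}. By the Abhyankar--Moh theorem \cite{AM}, an automorphism over $A/\p$ carries it to $(y,0)$. After rescaling the second coordinate this automorphism has Jacobian $1$, so it is a product of elementary ones by the Jung--van der Kulk theorem.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\begin{rem}
Nodes do occur for $m\geq3$. For instance, $r=x^{2}$ and $P=(y^{2},y^{3}-y,xy)$ give a proper action over $\C[x]$ by Lemma \ref{lem:proper}, and its curve is a nodal cubic.
\end{rem}

\section{Proper twin-triangular $\Ga$-actions which are not translations}

From now on $A=\C[x]$ and $r=x^{N}$, so that the actions take place on $\A^{m+2}_{\C}$.

\begin{thm}\label{thm:sharp}
a) For every $m\geq3$ and $N\geq2$, there is a proper twin-triangular action with $r=x^{N}$ which is not Zariski locally trivial. If $N\geq4$, its curve can be chosen with an ordinary triple point as its only singularity.

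b) For $m=3$ and every $N\geq27$, there is a twin-triangular derivation with $r=x^{N}$ which has a slice and whose kernel $R$ has the following property: the kernels of all nonzero locally nilpotent $\C$-derivations of $R$ lie in one proper subring of $R$. In particular $\Spec(R)\times\A^{1}\simeq\A^{5}$ and $\Spec(R)\not\simeq\A^{4}$, so that no automorphism of $\A^{5}$ conjugates the action to a translation.
\end{thm}

\subsection{Actions attached to configurations of skew lines}

\begin{parn}\label{par:constr}
Fix integers $1\leq e<N$ and lines $L_{i}=\{b_{i}+\lambda v_{i}\mid\lambda\in\C\}$ of $\C^{3}$, $i=1,\ldots,n$. We assume that they are pairwise skew, that is, $v_{i},v_{i'},b_{i'}-b_{i}$ are linearly independent for $i\neq i'$. We write $[v_{i}]\in\PP^{2}$ for the direction of $L_{i}$ and put $c=\prod_{i=1}^{n}(y-i)$. Choose $U,W\in\C[y]^{3}$ with
\[
U\equiv(y-i)v_{i},\qquad W\equiv b_{i}\pmod{(y-i)^{6N}},\qquad i=1,\ldots,n.
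\]
We can arrange that $U$ is unramified, and that outside $\{c=0\}$ it is injective and does not vanish. Indeed, add to $U$ the vector $c^{6N}(\alpha+\beta y)$ with $(\alpha,\beta)\in\C^{3}\times\C^{3}$. For $y\neq y'$ outside $\{c=0\}$, each of the equations $U(y)=0$, $U'(y)=0$ and $U(y)=U(y')$ imposes three independent conditions on $(\alpha,\beta)$. As $y,y'$ are only two parameters, a general $(\alpha,\beta)$ is suitable.

We let $\partial$ be the twin-triangular derivation defined by $r=x^{N}$ and $P=U+x^{e}W$. Since $B[x^{-1}]=\C[x^{\pm1},t][y]$, we have
\[
\C[x,t]\subset R\subset R[x^{-1}]=\C[x^{\pm1},\tau],\qquad\text{where }\tau=x^{-e}t.
\]
We put $R_{0}=R\cap(\C+x\C[x,\tau])$. On $\{y=i\}$ we have $\tau=b_{i}-x^{N-e}z$. Hence \emph{every element of $R_{0}$ is constant on the set $\{x=c=0\}$.}
\end{parn}

\begin{prop}\label{prop:lines}
The action generated by $\partial$ is proper. Let $f=\sum_{j}x^{-j}f_{j}(\tau)$ belong to $R$, let $f_{j}\neq0$ have degree $d$ and let $g$ be its homogeneous part of degree $d$. Then
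\begin{equation}\label{eq:mult}
(6N-1)\mult_{[v_{i}]}(g)\geq6j+(6e-1)d,\qquad i=1,\ldots,n.
\end{equation}
\end{prop}

\begin{proof}
In a collision $(V,y,y')$, the residue classes of $y$ and $y'$ are distinct and have the same image under $U$. So $y=i+u$ and $y'=i'+u'$, where $i\neq i'$ and $u,u'$ are non-units. Then
\[
P(y')-P(y)\equiv u'v_{i'}-uv_{i}+x^{e}(b_{i'}-b_{i})\pmod{(u^{2},u'^{2})}.
\]
The lines being skew, the components of this vector generate the ideal $(u,u',x^{e})$, which is not contained in $x^{N}V$. So there is no collision, and the action is proper by Lemma \ref{lem:proper}.

Now complete $v_{i}$ to a basis $v_{i},v',v''$ of $\C^{3}$ and define affine coordinates by $\tau=b_{i}+\lambda v_{i}+w_{1}v'+w_{2}v''$. Substitute $x=\xi^{6}$ and $y=i+\xi\eta$. Then $(y-i)^{6N}$ is divisible by $x^{N}$, so $P(y)=x^{e}b_{i}+\xi\eta v_{i}+x^{N}S$ with $S\in\C[\xi,\eta]^{3}$. Substituting further $z=S-\omega_{1}v'-\omega_{2}v''$, we obtain a homomorphism $B\to\C[\xi,\eta,\omega_{1},\omega_{2}]$. After inverting $x$, it sends
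\[
\lambda\mapsto\xi^{1-6e}\eta,\qquad w_{1}\mapsto\xi^{6(N-e)}\omega_{1},\qquad w_{2}\mapsto\xi^{6(N-e)}\omega_{2}.
\]
Distinct monomials in $x^{\pm1},\lambda,w_{1},w_{2}$ go to distinct monomials, and $f$ goes to a polynomial. If $k=\mult_{[v_{i}]}(g)$, then $f$ contains a monomial $x^{-j}\lambda^{d-k}w_{1}^{l}w_{2}^{k-l}$. Thus $-6j+(1-6e)(d-k)+6(N-e)k\geq0$, which is \eqref{eq:mult}.
\end{proof}

\begin{parn}\label{par:bezout}
We shall compare \eqref{eq:mult} with B\'ezout's theorem. Suppose that the plane curves of degree $q$ through $l$ given points have a finite base locus. A nonzero form of degree $d$ has no common component with a general one of these curves. So if it has multiplicity at least $k$ at the $l$ points, then $lk\leq qd$.
\end{parn}

\begin{proof}[Proof of Theorem \ref{thm:sharp} a)]
Let first $m=3$ and take $e=N-1$. Take for the $[v_{i}]$ the nine base points of a general pencil of cubics or, if $N\geq4$, three non-collinear points. Take the $b_{i}$ general. By \S\ref{par:bezout}, a nonzero form of degree $d$ has at some $[v_{i}]$ multiplicity at most $d/3$ in the first case and at most $2d/3$ in the second. The ratio $(6e-1)/(6N-1)$ exceeds $1/3$ for $N\geq2$ and $2/3$ for $N\geq4$. So for $j\geq0$, the inequalities \eqref{eq:mult} force $d=j=0$. This means that $R=R_{0}$, so all invariants are constant on $\Pi=\{x=0,\,y=1\}\simeq\A^{3}$.

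Suppose that some point of $\Pi$ has an equivariantly trivial open neighborhood, which we may take to be affine. Its complement is an invariant hypersurface $\{h=0\}$, possibly empty, with $h\in R$. Then $B_{h}=R_{h}[s]$ for a slice $s$, so the invariants separate the orbits in $\{h\neq0\}$. But $h$ is a nonzero constant on $\Pi$, so $\Pi$ would be a single orbit, which is absurd.

For $m>3$, put $P_{4}=\cdots=P_{m}=0$. The action remains proper, its ring of invariants is $R[z_{4},\ldots,z_{m}]$, and the same argument applies to $\Pi\times\{0\}$.
\end{proof}

\subsection{An equivariantly trivial action on $\A^{5}$ whose quotient is not $\A^{4}$}

\begin{parn}\label{par:general}
Let $N\geq27$. We apply \S\ref{par:constr} with $e=1$ and $n=5N$, and with $v_{i}=(1,\alpha_{i},\alpha_{i}')$ and $b_{i}=(0,\beta_{i},\beta_{i}')$, where the $4n$ numbers $\alpha_{i},\alpha_{i}',\beta_{i},\beta_{i}'$ are algebraically independent over $\Q$. Part b) of Theorem \ref{thm:sharp} follows from Propositions \ref{prop:hasslice} and \ref{prop:derksen} below, since each variable of a polynomial ring in four variables is annihilated by a partial derivative.

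We use the theorem of Hartshorne and Hirschowitz \cite{HH}: if $Y\subset\PP^{3}$ is a general union of $n$ lines, the restriction map $H^{0}(\PP^{3},\mathcal{O}(q))\to H^{0}(Y,\mathcal{O}_{Y}(q))$ has maximal rank for every $q\geq0$. For given $q$ this is an open condition defined over $\Q$, so it holds for our lines. For $q=N-1$ the map is surjective, because $5N^{2}\leq\binom{N+2}{3}$ when $N\geq27$.
\end{parn}

\begin{prop}\label{prop:hasslice}
The derivation $\partial$ has a slice, and $R_{0}\neq R$.
\end{prop}

\begin{proof}
By \S\ref{par:general}, there are polynomials $\Phi,\Psi$ of degree at most $N-1$ such that $\Phi(b_{i}+\lambda v_{i})=i$ and $\Psi(b_{i}+\lambda v_{i})=\lambda$ for all $i$. The polynomial
\[
Q(x,t)=x^{N-1}\bigl(\Phi(t/x)+x\Psi(t/x)\bigr)\in\C[x,t]
\]
takes the value $x^{N-1}y$ at $t=xb_{i}+(y-i)v_{i}$. Hence $Q(x,P)\equiv x^{N-1}y$ modulo $c^{6N}$. To verify \eqref{eq:approx}, it is thus enough to show that
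\begin{equation}\label{eq:cond}
c^{6N}\C[x,y]\subset\C[x,P]+x^{N}\C[x,y].
\end{equation}

Let $\m$ be the ideal of $\C[U]$ generated by the components of $U$, so that $\m\C[y]=c\C[y]$. We claim that $c^{j}\C[y]=\m^{j}$ for $j\geq n-1$. The finite $\C[U]$-module $\C[y]/\m^{j}$ is supported at $\m$, because $U$ is a closed embedding over the complement of the origin. So $c^{l}\C[y]\subset\m^{j}$ for large $l$. For $l\geq n-1$, forms of degree $l$ take arbitrary values at $v_{1},\ldots,v_{n}$, so $c^{l}\C[y]\subset\m^{l}+c^{l+1}\C[y]$. The claim follows by descending induction on $l$.

Let $J$ be the ideal $(x,c)$ of $\C[x,y]$ and let $j\geq n-1$. By the claim, every element of $J^{j}$ is congruent modulo $xJ^{j-1}$ to $G(U)$, for some polynomial $G$ vanishing to order at least $j$ at the origin. Moreover $G(U)\equiv G(U+xW)$ modulo $xJ^{j-1}$. So $J^{j}\subset\C[x,P]+xJ^{j-1}$. Applying this $N$ times, starting from $j=6N=n+N$, gives \eqref{eq:cond}.

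Lemma \ref{lem:slice} now provides a slice $s$. The invariant $\hat{y}=y-x^{N}s$ is not constant on $\{x=c=0\}$, so it does not belong to $R_{0}$.
\end{proof}

The subring generated by the kernels of the nonzero locally nilpotent derivations is known as the Derksen invariant. We bound it by passing to a graded ring, a method which goes back to Makar-Limanov and Derksen (see \cite{Fre}). Invariants of this kind also detect the examples of \cite{OAI,ADWW}.

\begin{prop}\label{prop:derksen}
The kernel of every nonzero locally nilpotent $\C$-derivation $D$ of $R$ is contained in $R_{0}$.
\end{prop}

\begin{proof}
Consider the rational form
\[
\Omega=x^{-2N}dx\wedge dt_{1}\wedge dt_{2}\wedge dt_{3}
\]
on the smooth fourfold $\Spec(R)$. From $y=\hat{y}+x^{N}s$ we get $\Omega\wedge ds=x^{-N}\Omega\wedge dy=\pm dx\wedge dy\wedge dz_{1}\wedge dz_{2}\wedge dz_{3}$. So $\Omega$ is regular and vanishes nowhere. Since $R^{*}=\C^{*}$ and $\Ga$ has no nontrivial character, the action generated by $D$ preserves $\Omega$.

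Grade $R[x^{-1}]=\C[x^{\pm1},\tau]$ by giving $x^{-j}\tau^{\mu}$ the degree $(j,|\mu|)$ in the lexicographically ordered group $\Z^{2}$. Write $\bar{f}$ for the homogeneous component of highest degree of $f\neq0$. The $\bar{f}$ with $f\in R$ span a graded subalgebra $H$ containing $x,t_{1},t_{2},t_{3}$. The extension of $D$ to $R[x^{-1}]$ is a finite sum of homogeneous derivations, and we let $\delta\neq0$ be the one of highest degree. For $f\in R$ and $l\geq1$, the element $\delta^{l}\bar{f}$ is either zero or the highest component of $D^{l}f$. So $\delta$ restricts to a locally nilpotent derivation of $H$. As $\Omega$ is homogeneous, $\delta$ preserves it.

Suppose that $Df=0$ for some $f\in R\setminus R_{0}$. Then $\delta$ annihilates
\[
\bar{f}=x^{-j}g(\tau)=x^{-(j+d)}g(t),
\]
where $g$ is a form of degree $d$, $j\geq0$ and $(j,d)\neq(0,0)$. By \eqref{eq:mult}, the multiplicities $k_{i}$ of $g$ at the points $[v_{i}]$ satisfy
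\[
(6N-1)k_{i}\geq6j+5d.
\]
In particular $d>0$. By \S\ref{par:bezout}, applied to the conics through four of the points, some $k_{i}$ is at most $d/2$. Hence $6(j+d)\leq(3N+\frac{1}{2})d$, and so $3(j+d)<(2N-1)d$. By Lemma \ref{lem:rational} below, every irreducible component of the plane curve $\{g=0\}$ is rational. Lemma \ref{lem:points}, applied to each irreducible factor of $g$, then gives $\sum k_{i}<4d$. But
\[
\sum_{i=1}^{5N}k_{i}\geq\frac{25N}{6N-1}\,d>4d,
\]
a contradiction.
\end{proof}

It remains to prove the two lemmas used above. In the first, $\C[x^{\pm1},t_{1},t_{2},t_{3}]$ is $\Z^{2}$-graded by the degree in $x$ and the total degree in $t$. This grading has the same homogeneous elements as the previous one. The division into two cases is the usual one for homogeneous derivations on varieties with a torus action \cite{Lie}.

\begin{lem}\label{lem:rational}
Let $H$ be a graded subalgebra of $\C[x^{\pm1},t]$ containing $\C[x,t]$, and let $\delta$ be a nonzero homogeneous locally nilpotent derivation of $H$ preserving $\Omega$. Suppose that $\Ker\delta$ contains $\phi=x^{-a}g(t)$, where $g$ is a form of degree $d>0$ and $3a<(2N-1)d$. Then every irreducible component of $\{g=0\}\subset\PP^{2}$ is rational.
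\end{lem}

\begin{proof}
Let $F=\C(x,t)$, and let $F_{0}=\C(\xi_{1},\xi_{2})$ be the function field of $\PP^{2}$, where $\xi_{1}=t_{2}/t_{1}$ and $\xi_{2}=t_{3}/t_{1}$. Let $K=\Frac(\Ker\delta)$ and choose a homogeneous $\sigma\in H$ with $\delta\sigma\neq0$ and $\delta^{2}\sigma=0$. Then $H\subset K[\sigma]$, $F=K(\sigma)$, and $K$ is the field of constants of $\delta$ in $F$. The coefficients of a homogeneous element of $H$, as a polynomial in $\sigma$, are homogeneous.

Let $K_{0}=K\cap F_{0}$, and let $\Lambda$ be the group of degrees of the nonzero homogeneous elements of $K$. Since $\Lambda+\Z\deg\sigma=\Z^{2}$, the rank $\rho$ of $\Lambda$ is $1$ or $2$. As $\Ker\delta$ is graded, $K=K_{0}(u_{1},\ldots,u_{\rho})$, where the $u_{l}$ are homogeneous and their degrees form a basis of $\Lambda$.

We make three observations.
\begin{enumerate}
\item If $\Theta$ is a nonzero $3$-form of $K$, then $\delta$ preserves $d\sigma\wedge\Theta$. So $\Omega\in K\cdot d\sigma\wedge\Theta$.
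\item If $u,u'\in F$ are homogeneous with independent degrees, then
\[
\Omega\in\C^{*}\cdot x^{1-2N}t_{1}^{3}\,\frac{du}{u}\wedge\frac{du'}{u'}\wedge d\xi_{1}\wedge d\xi_{2}.
\]
This is clear for $(u,u')=(x,t_{1})$, and in general $u,u'$ are Laurent monomials in $x,t_{1}$ times elements of $F_{0}$.
\item No valuation $\nu$ of $F$ attached to an irreducible polynomial of $K[\sigma]$ satisfies both $\nu(x^{1-2N}t_{1}^{3})\geq0$ and $\nu(g/t_{1}^{d})\geq0$ with one inequality strict. Indeed $\nu(x)\geq0$, and $\phi\in K$ gives
\[
0=3\nu(\phi)=\bigl((2N-1)d-3a\bigr)\nu(x)+d\,\nu(x^{1-2N}t_{1}^{3})+3\nu(g/t_{1}^{d}).
\]
\end{enumerate}

Suppose that $\rho=1$. Then $t_{1},t_{2},t_{3}$ are $K$-multiples of one and the same power of $\sigma$, so $F_{0}\subset K$. By (1), and by (2) for the pair $(\sigma,u_{1})$, we have $x^{1-2N}t_{1}^{3}\in K\sigma$. The valuation attached to $\sigma$ contradicts (3).

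So $\rho=2$. Let $w$ be the index of $\Lambda$ in $\Z^{2}$, and choose a homogeneous $u\in K$ such that $\zeta=\sigma^{w}/u$ has degree zero. Then $F_{0}=K_{0}(\zeta)$. The field $K_{0}$ has transcendence degree one, so $K_{0}=\C(\theta)$ by L\"uroth's theorem. By (1), and by (2) for the pair $(u_{1},u_{2})$, we have
\[
x^{1-2N}t_{1}^{3}\in K\sigma h,\qquad\text{where }h=\frac{d\zeta\wedge d\theta}{\zeta\,d\xi_{1}\wedge d\xi_{2}}\in F_{0}.
\]
Suppose that $\{g=0\}$ has an irrational component $\Gamma$. The birational map $(\theta,\zeta):\PP^{2}\dashrightarrow\PP^{1}\times\PP^{1}$ contracts only rational curves, so it is an isomorphism at the generic point of $\Gamma$. The image of $\Gamma$ is not a fiber of either projection. Hence $h$ is a unit at the generic point of $\Gamma$, and $\Gamma$ corresponds to an irreducible polynomial $p\in K_{0}[\zeta]$ with $p(0)\neq0$. Let $\nu$ be the valuation attached to an irreducible factor of $p(\sigma^{w}/u)$ in $K[\sigma]$. Then $\nu(\sigma)=0$, and $\nu$ restricts on $F_{0}$ to a positive multiple of the order of vanishing along $\Gamma$. So $\nu(x^{1-2N}t_{1}^{3})=0$ and $\nu(g/t_{1}^{d})>0$, which contradicts (3).
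\end{proof}

The second lemma rests on the familiar device of moving one point while fixing the others, as in \cite{Xu}.

\begin{lem}\label{lem:points}
Let $\pi_{1},\ldots,\pi_{n}\in\C^{2}\subset\PP^{2}$ be points whose $2n$ coordinates are algebraically independent over $\Q$. If an irreducible rational curve of degree $d$ has multiplicity $k_{i}$ at $\pi_{i}$, then $\sum k_{i}<4d$.
\end{lem}

\begin{proof}
We may assume that $k_{1}>0$. Parametrize the curve birationally by a triple $\gamma(s)$ of coprime polynomials of degree at most $d$, in such a way that $s=\infty$ is sent to none of the $\pi_{i}$. Let $\xi=(\gamma_{2}/\gamma_{1},\gamma_{3}/\gamma_{1})$ be the parametrization in the chart $\C^{2}$. Choose a derivation $\vartheta$ of the field $\C$ such that $\vartheta\pi_{i}=0$ for $i\geq2$ and such that the vector $\vartheta\pi_{1}$ is transverse to the tangent line of a chosen branch at $\pi_{1}$. Extend it to $\C(s)$ by $\vartheta s=0$. Then
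\[
E=\det(\gamma,\gamma',\vartheta\gamma)=\gamma_{1}^{3}\det(\xi',\vartheta\xi)
\]
is a polynomial of degree less than $3d$. At a branch of multiplicity $\mu$ through $\pi_{i}$, write $\xi=\pi_{i}+(s-s_{0})^{\mu}\psi$ with $\psi(s_{0})\neq0$. Then $\vartheta\xi=\vartheta\pi_{i}-\vartheta(s_{0})\xi'+O((s-s_{0})^{\mu})$, whence
\[
\det(\xi',\vartheta\xi)=\det(\xi',\vartheta\pi_{i})+O\bigl((s-s_{0})^{2\mu-1}\bigr).
\]
At the chosen branch through $\pi_{1}$ this has order exactly $\mu-1$, so $E\neq0$. At every branch through $\pi_{i}$ with $i\geq2$, it has order at least $2\mu-1\geq\mu$. So $\sum_{i\geq2}k_{i}<3d$, and we conclude with $k_{1}\leq d$.
\end{proof}

\end{document}
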